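\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bo}{\boxtimes}
\newcommand{\ee}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Span}{\operatorname{span}}
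\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\GL}{\operatorname{GL}}

\title[Rational vertex operator algebras from quadratic units]
{Strongly rational vertex operator algebras from real quadratic units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $t>1$ satisfy $t+t^{-1}=m$ for an integer $m\ge3$. We prove that, for every $N\ge2$, the principal $W$-algebra of $\mathfrak{sl}_N$ at the irrational level $t-N$ has a strongly rational conformal extension. The case $N=2$ realizes the vacuum characters of Flohr's parabolic models, which carry non-unitary Haagerup--Izumi modular data, for all $m$. For even $m$ there is a $\mathfrak{gl}_N$ version. We determine its number of simple modules and its $\operatorname{SL}_2(\Z)$-representation. Its modular tensor category has Frobenius--Perron dimension $t^{-N^2}|\GL_N(\mathbb F_t)|^2$, where the order polynomial of the general linear group is evaluated at the unit $t$.
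\end{abstract}
\maketitle

\section{Introduction}
\subsection{Rational vertex operator algebras beyond orbifolds}
A vertex operator algebra is called \emph{strongly rational} when it is simple, self-contragredient, of CFT type, $C_2$-cofinite and rational. Its modules then form a modular tensor category \cite{HuangMod}. Most known examples come from lattices, affine Lie algebras and $W$-algebras at rational levels, through tensor products, extensions, cosets and finite orbifolds. The orbifold step is now settled. Xu showed that the twisted modules for a finite group $G$ form a $G$-crossed braided fusion category \cite{Xu}, and Riesen proved that the fixed-point algebra is strongly rational \cite{Riesen}. There remains the question of which rational theories these constructions miss.

The test case has been the Haagerup--Izumi modular data studied by Evans and Gannon \cite{EG}. Infinite families of Haagerup--Izumi and near-group fusion categories were recently constructed in \cite{HuangTC,RW,GSY}. Vertex operator algebras for the Haagerup center were found by Riesen, T.-C.~Huang and Jiao; see \cite{DJX}, and see \cite{ER} for further Haagerup--Izumi centers.

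A non-unitary series has a longer history. In 1993 Flohr proposed rational extensions of the Virasoro algebra with effective central charge one and theta-function characters \cite{Flohr}. Gang, Kim and Lee obtained non-unitary Haagerup--Izumi data from the S-fold theories $\mathcal S_k$ for $\operatorname{SU}(2)$ and predicted rational boundary theories \cite{GK,GKL}. Evans constructed a vertex operator algebra for $\mathcal S_k$, related it to Flohr's characters, and proved by computation that it is strongly rational for $5\le k\le11$ \cite{Evans}. The extension to groups of higher rank is proposed as a problem in \cite{GK}.

We prove strong rationality for the whole series, and for its analogue in every rank of type $A$.

\subsection{The main results}
Fix integers $N\ge2$ and $m\ge3$, and define $t>1$ by
\[
 t+t^{-1}=m .
\]
Let $W^0$ be the principal $W$-algebra of $\mathfrak{sl}_N$ at level $t-N$. Since $t$ is irrational, $W^0$ has a continuum of simple modules. Among them are the Arakawa--Frenkel modules $T^0_{\lambda,\mu}$, indexed by pairs of dominant weights. Let $Q$ be the root lattice, $\rho$ the Weyl vector and $S_N$ the Weyl group.

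\begin{theorem}\label{thm:main}
For all $N\ge2$ and $m\ge3$, the $W^0$-module
\[
 U_{N,m}=\bigoplus_{\lambda\in Q\ \mathrm{dominant}}T^0_{\lambda,\lambda}
\]
carries the structure of a strongly rational vertex operator algebra. Its central charge is $(N-1)(1-(m-2)N(N+1))$, its effective central charge is $N-1$, and its character is
\begin{equation}\label{eq:char}
 \frac1{N!\,\eta^{N-1}}\sum_{w\in S_N}\sgn(w)\sum_{y\in\rho+Q}q^{(y,(m-w-w^{-1})y)/2}.
\end{equation}
\end{theorem}

Let $V_{N,m}$ be the corresponding sum for $\mathfrak{gl}_N$, taken over all dominant $\lambda\in\Z^N$. For $w\in S_N$, let $L_w$ be the lattice $\Z^N$ with Gram matrix $m-w-w^{-1}$.

\begin{theorem}\label{thm:gl}
Let $m$ be even. Then $V_{N,m}$ is a strongly rational vertex operator algebra with the following properties.
\begin{enumerate}
\item Its $\operatorname{SL}_2(\Z)$-representation on trace functions is the space of $S_N$-invariants in the sum of Weil representations $\bigoplus_{w\in S_N}\C[L_w^*/L_w]$, twisted by the multiplier of $\eta^{-N}$.
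\item The number of its simple modules is the coefficient of $z^N$ in
\[
 \prod_{k\ge1}\frac{(1-z^k)^2}{(1-tz^k)(1-t^{-1}z^k)} .
\]
\item The Frobenius--Perron dimensions of its modules lie in $\Q(t)$, and
\[
 \FP\bigl(\operatorname{Rep}V_{N,m}\bigr)=t^{-N}\prod_{i=1}^N(t^i-1)^2 .
\]
\end{enumerate}
\end{theorem}

The number in (iii) is irrational, and every real quadratic field occurs as $\Q(t)$ for some even $m$. The formulas resemble those for a finite general linear group. For a prime power $t$, the number in (iii) would be $t^{-N^2}|\GL_N(\mathbb F_t)|^2$, and the class numbers of the groups $\GL_N(\mathbb F_t)$ have generating function $\prod_k(1-z^k)/(1-tz^k)$. For $N=2$ and $N=3$, part (ii) gives $(m-2)(m+1)$ and $(m-1)(m^2-4)$ simple modules. We know of no earlier construction of these families of modular categories for $N\ge3$.

All the algebras are non-unitary. We do not compute individual fusion rules, and the proof is specific to type $A$.

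\subsection{Outline of the proof}
A $W$-algebra at irrational level has two commuting quantum group categories of modules, with parameters $e^{\pi i/t}$ and $e^{\pi it}$. Gluing different algebras along such categories is a known technique \cite{CG,FG,CKM2}. When $t+t^{-1}$ is an integer, the two categories of a single algebra can be glued to each other (Proposition~\ref{prop:construct}). The main work is to prove finiteness and semisimplicity.

A point of the associated variety determines a vector $p\in\C^N$. The leading term of an $(N+1)$-point function shows that $t$ times the largest coordinate of $p$ is again a coordinate. Hence $p=0$, which gives $C_2$-cofiniteness (Theorem~\ref{thm:C2}).

For semisimplicity we show that every pseudo-trace is an ordinary trace. Restricted to the $W$-algebra, a pseudo-trace is a distribution on the space of highest weights. The gluing identifies two loop operators (Theorem~\ref{thm:loop}). This confines the non-ordinary part of the distribution to finitely many hyperplanes. The modular $S$-transformation acts as a Fourier transform, so this part vanishes (Proposition~\ref{prop:uncertainty}). A spanning theorem (Proposition~\ref{prop:span}) shows that nothing is lost on restriction. The same distributions then give Theorem~\ref{thm:gl}.

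\subsection{Proof dependencies}
The main external inputs are stated in Section~\ref{sec:prelim}. They include the recent preprints \cite{HuangC1,CDN,GZ,McRae2}. Section~\ref{sec:loop} uses the method of Ward connections in the form found in \cite{Xu}. Sections~\ref{sec:C2} and~\ref{sec:loop} are independent of each other, and both enter Section~\ref{sec:dist}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Modules and modes}
A module $M$ is a direct sum of generalized $L_0$-eigenspaces $M_h$, with $\bigoplus_{\Re h\le r}M_h$ finite-dimensional for every $r$. Its contragredient is $M'$. Write $Y(v,z)=\sum v_{(n)}z^{-n-1}$, $v_{[n]}=v_{(\wt v-1+n)}$ and $o(v)=v_{[0]}$. In a $\Z$-graded vertex superalgebra, Zhu's products \cite{Zhu} satisfy
\begin{equation}\label{eq:zhu}
\begin{aligned}
 o(u*v)&=o(u)o(v)+\sum_{n\ge1}(u_{[-n]}v_{[n]}\pm v_{[-n]}u_{[n]}),\\
 o(u\circ v)&=\sum_{n\ge1}n(u_{[-n]}v_{[n]}\pm v_{[-n]}u_{[n]}).
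\end{aligned}
\end{equation}
On a finite-dimensional subspace of a module, a product of modes is a sum of single modes \cite[Proposition~4.5.7]{LL}. Thus a product of total degree zero acts as one zero mode $o(v)$ on any given finite collection of weight spaces. In particular, identities between traces of zero modes extend to such products.

\subsection{The $W$-algebra}
Let $\h=\C^N$, with orthonormal basis $\ee_a$, and let $\h_0$ be its trace-zero subspace. Let $P_+\subset\Z^N$ be the set of weakly decreasing vectors. For $\lambda\in P_+$ put $|\lambda|=\sum\lambda_a$ and $\|\lambda\|=\sum|\lambda_a|$, and let $\lambda^*$ be the dual weight. Set
\[
 \alpha_+=t^{-1/2},\qquad\alpha_-=-t^{1/2},\qquad\beta=\alpha_++\alpha_-,\qquad
 \Gamma=\alpha_+\Z^N+\alpha_-\Z^N .
\]
Then $\beta^2=m-2$, and $\alpha_+,\alpha_-$ are linearly independent over $\Q$.

Let $\pi$ be the Heisenberg algebra with orthonormal generators $J_1,\dots,J_N$. The subalgebra $W\subset\pi$ is freely generated by the coefficients $u_1,\dots,u_N$ of the Miura operator
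\[
 (J_1-\beta\partial)\cdots(J_N-\beta\partial)=\sum_{k=0}^Nu_k(-\beta\partial)^{N-k}.
\]
We have $W=W^0\otimes H$, where $H$ is generated by $J=u_1$. The central charge of $W$ is $N-12\beta^2\rho^2$. For $p\in\h$, let $\pi_p$ be the Fock module on which $o(J_a)=p_a-\beta\rho_a$. We call $p$ its \emph{momentum}. Its lowest weight is $h(p)=(p^2-\beta^2\rho^2)/2$. We use the following facts.

\begin{enumerate}[label=\textup{(W\arabic*)}]
\item Let $f_u(p)$ be the eigenvalue of $o(u)$ on the top vector of $\pi_p$. The map $u\mapsto f_u$ identifies the Zhu algebra $A(W)$ with $\C[\h]^{S_N}$. Let $\bar f_u$ be the part of $f_u$ of degree $\wt u$. The map $u\mapsto\bar f_u$ identifies $R_W=W/C_2(W)$ with the same ring, with zero Poisson bracket \cite{Arakawa}. Write $L(p)$, $p\in\h/S_N$, for the simple modules.

\item The set $\h/S_N$ is partitioned into linkage classes. Each has at most $N!$ points and lies in the image of one coset of $\Gamma$. The Verma module of momentum $p$ and $\pi_p$ have finite length, with composition factors in the class of $p$. Simple modules in different classes have no extensions. This is the linkage principle \cite{Arakawa,Dhillon}; at irrational level, every integral Weyl group embeds in $S_N$.

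\item For $\lambda,\mu\in P_+$ put $p_{\lambda,\mu}=\alpha_+(\lambda+\rho)+\alpha_-(\mu+\rho)$ and $T_{\lambda,\mu}=L(p_{\lambda,\mu})$. This is the submodule of $\pi_{p_{\lambda,\mu}}$ generated by the top vector. It has a resolution by Fock modules \cite{AF}, which gives
\begin{equation}\label{eq:BGG}
 [T_{\lambda,\mu}]=\sum_{w\in S_N}\sgn(w)\,[\pi_{\alpha_+w(\lambda+\rho)+\alpha_-(\mu+\rho)}].
\end{equation}

\item The $C_1$-cofinite $W$-modules form a vertex tensor category \cite{HuangC1}. The $T_{\lambda,0}$ are the simple objects of a rigid semisimple tensor subcategory $\cC^+$ with the fusion rules of $\GL_N$ \cite{CDN}. By the duality theorem of \cite{AF}, the $T_{0,\mu}$ give a second such subcategory $\cC^-$.
\end{enumerate}

The cited results concern $W^0$. We have tensored them with Fock modules for $H$; thus $T_{\lambda,\mu}$ is $T^0_{\lambda,\mu}$ times a Fock module. The automorphism $J_a\mapsto-J_{N+1-a}$ preserves $W$, and it carries $L(p)$ to $L(-p)=L(p)'$.

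For a $W$-module $X$ put $C_1(X)=\Span\{u_{(-1)}x:u\in W,\ \wt u>0\}$ and $C_2^W(X)=\Span\{u_{(-2)}x:u\in W\}$. A \emph{complement} in $X$ is a graded subspace $K$ with $X=K\oplus C_1(X)$. The next lemma is standard; part (ii) is Nahm's bound \cite{Nahm}.

\begin{lemma}\label{lem:reduce}
Let $K_i$ be a complement in $X_i$.
\begin{enumerate}
\item Suppose the $X_i$ are $W$-submodules of a vertex superalgebra $A\supset W$. Put $F(a_1,\dots,a_k)=Y(a_1,z_1)\cdots Y(a_k,z_k)\mathbf1$. Modulo $C_1(A)$, the coefficients of $F$ with $a_i\in X_i$ are spanned by those with $a_i\in K_i$.
\item Suppose $M$ is spanned by the coefficients of an intertwining operator $\cY:X_1\times X_2\to M$. Then $M/C_1(M)$ is spanned by the coefficients on $K_1\times K_2$, and its dimension is at most $\dim K_1\dim K_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $u\in W$, the commutator formula gives
\begin{equation}\label{eq:ward}
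 F(\dots,u_{(-1)}a_i,\dots)=\sum_{n\ge0}z_i^nu_{(-n-1)}F(a_1,\dots,a_k)
 +\sum_{j\ne i}\sum_{n\ge0}\frac{F(\dots,u_{(n)}a_j,\dots)}{(z_i-z_j)^{n+1}} .
\end{equation}
The first sum lies in $C_1$, and the arguments in the second have smaller total weight. Induction proves (i), and the same calculation proves the first part of (ii). For a homogeneous functional $\psi$ on $M/C_1(M)$, consider the vector $(\psi(\cY(a,z)b))_{a,b}$, indexed by bases of $K_1$ and $K_2$. It determines $\psi$. Reducing $L_{-1}a$ shows that it solves a first-order linear system independent of $\psi$. This gives the bound.
\end{proof}

\subsection{Pseudo-traces}
Let $E$ be a finite-dimensional algebra and $\varphi$ a symmetric linear function on $E$. Composing $\varphi$ with the Hattori--Stallings trace gives a trace $\tr^\varphi$ on endomorphisms of finitely generated projective $E$-modules. It satisfies $\tr^\varphi(fg)=\tr^\varphi(gf)$.

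Let $A$ be a simple self-contragredient $C_2$-cofinite vertex operator algebra of CFT type. Let $P$ be a projective generator of its module category, and put $E=\End_A(P)$.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item Each $P_h$ is projective over $E$. The map
\[
 \varphi\longmapsto Z(v,\tau)=\sum_h\tr^\varphi_{P_h}o(v)q^{L_0-c/24}
\]
is an isomorphism onto the space of torus one-point functions \cite{Miyamoto1,GZ}. That space is stable under $\operatorname{SL}_2(\Z)$. In particular it is stable under $(SZ)(v,\tau)=\tau^{-\wt[v]}Z(v,-1/\tau)$, where $\wt[v]$ is Zhu's square-bracket weight.
\item The module category is a factorizable finite ribbon category \cite{McRae1,McRae2}. Hence $E$ has a nondegenerate symmetric linear function \cite{GR}.
\end{enumerate}

\section{Construction of the algebras}
\subsection{The fundamental modules}
The following free-field calculation is of a familiar kind; compare \cite{PR}.

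\begin{lemma}\label{lem:fund}
Let $X$ be $T_{\ee_1,0}$ or $T_{0,\ee_1}$, with top vector $v$. Then $X=C_1(X)+\Span\{L_{-1}^iv:0\le i<N\}$.
\end{lemma}
\begin{proof}
Realize $X$ in $\pi_{\beta\rho+\alpha\ee_1}$, where $\alpha=\alpha_\pm$. Let $u_k'$ be the coefficients of the Miura operator formed from $J_2,\dots,J_N$. Then $u_k=u_k'+J_1u_{k-1}'-\beta\partial u_{k-1}'$. Put $v_k=(u_k')_{(-1)}v$, so that $v_0=v$ and $v_N=0$. Since $\alpha-\beta=\alpha^{-1}$, we get
\[
 (u_k)_{(j)}v=0\ \ (j>0),\qquad (u_k)_{(0)}v=\alpha v_{k-1},\qquad
 (u_k)_{(-1)}v=v_k+\alpha^{-1}L_{-1}v_{k-1}.
\]
Thus $v_k\equiv(-\alpha^{-1}L_{-1})^kv$ modulo $C_1(X)$. Order monomials in the modes $(u_k)_{(j)}$ with $j<0$ on the left and $j>0$ on the right. This shows that $X/C_1(X)$ is generated from $v$ by the $(u_k)_{(0)}$. These operators preserve $C_1(X)$ and commute with $L_{-1}$, and the lemma follows.
\end{proof}

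\begin{definition}
A finite $S_N$-stable set $\Sigma\subset\h$ is a \emph{shift set} for a simple $W$-module $X$ if two conditions hold. First, $\dim X/C_1(X)\le|\Sigma|$. Second, for $p$ in a Zariski-dense set there are nonzero intertwining operators $X\times L(p)\to L(p+\sigma)$ for all $\sigma\in\Sigma$.
\end{definition}

By Lemma~\ref{lem:fund} and (W4), the modules $T_{\ee_1,0}$ and $T_{0,\ee_1}$ have shift sets $\{\alpha_+\ee_a\}$ and $\{\alpha_-\ee_a\}$.

\begin{lemma}\label{lem:shift}
Let $\Sigma$ be a shift set for $X$, and let $p\in\h$ be arbitrary.
\begin{enumerate}
\item If there is a nonzero intertwining operator $X\times L(p)\to L(p')$, then $p'\in S_N(p+\Sigma)$.
\item The operators $u_{(0)}$, $u\in W$, commute on the fiber at $p$ of the $R_W$-module $X/C_2^W(X)$. Every joint eigenvalue has the form $u\mapsto\partial_\sigma\bar f_u(p)$ with $\sigma\in\Sigma$.
\end{enumerate}
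\end{lemma}
\begin{proof}
The Frenkel--Zhu bimodule $A(X)$ is generated over the right copy of $A(W)$ by a complement. A nonzero intertwining operator $X\times L(p)\to L(p')$ gives a nonzero bimodule map from $A(X)$ to the one-dimensional bimodule with characters $(p',p)$ \cite{Li1}. On a dense set, the fiber of $A(X)$ at $p$ therefore has $|\Sigma|$ distinct characters as quotients. So $A(X)$ is free of rank $|\Sigma|$ on a basis of the complement. Moreover, left multiplication by $f\in A(W)$ has characteristic polynomial $\prod_\sigma(y-f(p+\sigma))$. This proves (i).

Filter $A(X)$ by weight. The surjection $X/C_2^W(X)\to\operatorname{gr}A(X)$ is an isomorphism, since the target is free on the generators of the source. The commuting operators $\delta_u(x)=u*x-x*u$ have degree $\wt u-1$ and symbol $u_{(0)}$. For indeterminates $c_u$ we have
\[
 \det\Bigl(y-\sum c_u\delta_u\Bigr)=\prod_{\sigma\in\Sigma}\Bigl(y-\sum c_u\bigl(f_u(p+\sigma)-f_u(p)\bigr)\Bigr).
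\]
Give $c_u$ degree $1-\wt u$ and take the top-degree parts. This proves (ii).
\end{proof}

\begin{proposition}\label{prop:fusion}
We have $T_{\lambda,0}\bo T_{0,\mu}\cong T_{\lambda,\mu}$. The tensor product is a fully faithful braided functor from the Deligne product of $\cC^+$ and $\cC^-$ to $W$-modules.
\end{proposition}
\begin{proof}
Put $Y=T_{\lambda,0}\bo T_{0,\mu}$. The only simple object common to $\cC^+$ and $\cC^-$ is $W$. Rigidity therefore gives $\End(Y)=\C$.

Adding a multiple of $(1,\dots,1)$ to a weight changes only the Fock factor. We may thus assume that $\lambda,\mu$ are nonzero partitions, and use induction on their size. Remove a box from each to obtain $\lambda'$ and $\mu'$. Then $Y$ is a summand of both $T_{\ee_1,0}\bo T_{\lambda',\mu}$ and $T_{0,\ee_1}\bo T_{\lambda,\mu'}$. By Lemma~\ref{lem:shift}, the momentum of a simple quotient of $Y$ is conjugate to some $p_{\lambda',\mu}+\alpha_+\ee_a$ and to some $p_{\lambda,\mu'}+\alpha_-\ee_b$. Comparing coefficients of $\alpha_+$ gives $\lambda'+\ee_a=\lambda$. Hence $Y$ maps onto $T_{\lambda,\mu}$.

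Applying the automorphism $J_a\mapsto-J_{N+1-a}$, the dual of $Y$ maps onto $T_{\lambda,\mu}'$. By rigidity there is a nonzero map $T_{\lambda,\mu}\to Y$. The composite $Y\to T_{\lambda,\mu}\to Y$ is a nonzero scalar, so $Y\cong T_{\lambda,\mu}$. Finally, $h(p_{\lambda,\mu})-h(p_{\lambda,0})-h(p_{0,\mu})=-(\lambda,\mu)$ is an integer. Thus $\cC^+$ and $\cC^-$ centralize each other.
\end{proof}

Put $T_\lambda=T_{\lambda,\lambda}$, $T=T_{\ee_1}$ and $\bar T=T_{-\ee_N}$. By Proposition~\ref{prop:fusion} and Lemma~\ref{lem:reduce}(ii),
\begin{equation}\label{eq:Tshift}
 T\text{ has shift set }\{\alpha_+\ee_a+\alpha_-\ee_b:1\le a,b\le N\}.
\end{equation}
The lowest weight of $T_\lambda$ is
\[
 h_\lambda=\tfrac12(m-2)(\lambda,\lambda+2\rho)\in\tfrac12mN|\lambda|+\Z .
\]

\subsection{Gluing the two categories}
\begin{proposition}\label{prop:construct}
The sum $V=V_{N,m}=\bigoplus_{\lambda\in P_+}T_\lambda$ is a simple vertex superalgebra extending $W$, in which $T_\lambda$ has parity $m|\lambda|$. The products of $T_\lambda$ with $T_\mu$ span the sum of the $T_\nu$ for which $\nu$ occurs in $\lambda\otimes\mu$.
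\end{proposition}
\begin{proof}
Let $X$ and $\alpha$ be as in Lemma~\ref{lem:fund}. By that lemma, a nonzero intertwining operator from $X\times X$ to a simple module has a nonzero coefficient on the three top vectors. For the symmetric and exterior squares, this coefficient is a multiple of $z^{\alpha^2}$ and of $z^{1-\alpha^2}$, respectively. The corresponding eigenvalues of the braiding in $\cC^\pm$ are therefore $(q_\pm,-q_\pm^{-1})$, where
\[
 q_+=e^{\pi i/t},\qquad q_-=e^{\pi it}=(-1)^mq_+^{-1}.
\]
The same eigenvalues occur for $X'$.

The numbers $q_\pm$ are not roots of unity. A rigid semisimple braided category with the fusion rules of $\GL_N$ is then determined by these two eigenvalues. It is the semisimplification of the oriented skein category, that is, the category of modules for $U_{q_\pm}(\mathfrak{gl}_N)$ \cite{KW,Brundan}. Give $T_{0,\mu}$ the parity $m|\mu|$. We obtain a braid-reversed equivalence $\cC^+\to\cC^-$ with $T_{\lambda^*,0}\mapsto T_{0,\lambda}$.

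The canonical algebra of this equivalence \cite{CKM2} is a commutative superalgebra structure on $\bigoplus T_{\lambda,0}\bo T_{0,\lambda}$. Its product is given by the canonical elements of the fusion spaces, so every allowed component is nonzero. By Proposition~\ref{prop:fusion} and \cite{CKM1,CMY}, it defines a vertex superalgebra. This superalgebra is simple, because the $T_\lambda$ are simple and pairwise non-isomorphic and $T_\lambda\cdot T_{\lambda^*}\supset W$.
\end{proof}

Grade $V$ by the \emph{charge} $l=|\lambda|$, which is the eigenvalue of $o(J)/\beta$. Then
\[
 V=\bigoplus_{l\in\Z}V^{(l)},\qquad V^{(l)}=U^{(l)}\otimes F_{l\kappa},\qquad\kappa=\beta/\sqrt N,
\]
where $F_s$ is the Fock module for $H$ of lowest weight $s^2/2$. We put $U=U_{N,m}=U^{(0)}$. It is a simple vertex operator algebra of CFT type with $U_1=0$, so it is self-contragredient. If $m$ is even, then $V$ is a vertex operator algebra of CFT type with $V_1=\C J$, and it too is self-contragredient.

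\subsection{Generation of the neutral part}
\begin{proposition}\label{prop:span}
The space $V^{(0)}$ is spanned by $W$, $C_1(V^{(0)})$, and the vectors $a_{(-1)}b$ with $a\in V^{(l)}$, $b\in V^{(-l)}$ and $l>0$.
\end{proposition}
\begin{proof}
Realize $T$ in $\pi_{\beta(\rho+\ee_1)}$ as the image of the Fock intertwining operator on $T_{\ee_1,0}\times T_{0,\ee_1}$. By Lemmas~\ref{lem:fund} and~\ref{lem:reduce}(ii), $T$ has a complement $K$ whose vectors involve only the modes of $J_1$. Similarly, $\bar T$ has a complement $\bar K$ involving only $J_N$. The Fock intertwining operator $T\times\bar T\to\pi_{\beta(\rho+\ee_1-\ee_N)}$ therefore has no singular terms on $K\times\bar K$.

The image of this operator is a quotient of $T\bo\bar T$, so it is semisimple. It contains the top vector, so it has $T_{\ee_1-\ee_N}$ as a summand. The corresponding fusion rule is one. In $V$ we have $T\cdot\bar T=W\oplus T_{\ee_1-\ee_N}$, and we conclude that
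\begin{equation}\label{eq:regular}
 a_{(j)}b\in W\qquad(a\in K,\ b\in\bar K,\ j\ge0).
\end{equation}

The spaces $G_k=\bigoplus_{\|\lambda\|\le k}T_\lambda$ form a multiplicative filtration of $V$. By \eqref{eq:regular}, $K$ and $\bar K$ generate supercommuting subalgebras of $\operatorname{gr}V$. Suppose $|\lambda|=0$ and $\|\lambda\|=2l>0$. Then $T_\lambda$ lies in the span of products of $l$ vectors of $T$ and $l$ vectors of $\bar T$. By Lemma~\ref{lem:reduce}(i), modulo $C_1(V^{(0)})$ we may take these vectors in $K$ and $\bar K$. Modulo $G_{2l-1}$, such a product is a sum of terms $a_{(-1)}b$, where $a$ is an $l$-fold product from $K$ and $b$ is one from $\bar K$. Induction on $l$ completes the proof.
\end{proof}

\section{$C_2$-cofiniteness}\label{sec:C2}
For even $m$ put $V^\sharp=V$. For odd $m$, consider $V\otimes V_\Z$, where $V_\Z$ is the lattice superalgebra. Let $V^\sharp$ be the commutant of the Heisenberg field which measures the difference of the two charges. It is a simple, purely even vertex algebra of the form $\bigoplus_lU^{(l)}\otimes F_{l\kappa'}$, with $\kappa'^2=\kappa^2+1$. Only the Fock factors have changed, and we keep the names $W$, $T_\lambda$, $T$ and $\bar T$ for its summands. Their weights have increased by $l^2/2$. In both cases the summands with $N\mid l$ form $U\otimes V_L$, for a positive definite even lattice $L$ of rank one.

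\begin{theorem}\label{thm:C2}
The algebras $V^\sharp$ and $U$ are $C_2$-cofinite.
\end{theorem}
\begin{proof}
Put $R=V^\sharp/C_2(V^\sharp)$, and let $F$ be as in Lemma~\ref{lem:reduce}. Li's filtration \cite{Li2} shows that
\begin{equation}\label{eq:degree}
 \text{every coefficient of $F$ of positive total degree in $z_1,\dots,z_k$ lies in $C_2(V^\sharp)$.}
\end{equation}

We first show that $R$ is finite over $R_W$. Let $\psi$ be a functional on the weight-$n$ space which kills $C_2(V^\sharp)+C_1(V^\sharp)$ and is nonzero on $T_\lambda$. The module $T_\lambda$ lies in the span of $\|\lambda\|$-fold products from $T\oplus\bar T$. By Lemma~\ref{lem:reduce}(i), we have $\psi(F(a_1,\dots,a_{\|\lambda\|}))\ne0$ for some homogeneous $a_i$ in a fixed finite-dimensional complement. Let $d$ bound the weights in that complement. Then \eqref{eq:degree} gives
\[
 \tfrac12(m-2)(\lambda,\lambda)\le n\le d\|\lambda\| .
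\]
So $n$ is bounded, and $R$ is finite over $R_W$ by the graded Nakayama lemma.

Now let $\chi$ be a character of $R$, with $\chi(u)=\bar f_u(p)$ for $u\in W$. It suffices to prove that $p=0$. Since $V_L$ is $C_2$-cofinite, $\chi(J)=0$, and so $p\in\h_0$. For $u\in W$, the derivation $u_{(0)}$ of $R$ kills the image of $R_W$. It preserves each minimal prime. It vanishes on the corresponding quotient domain, because that domain is algebraic over the constants. Hence $\chi\circ u_{(0)}=0$.

Take $a_1,\dots,a_N\in T$ and $a_{N+1}\in T_{(-1,\dots,-1)}$. By \eqref{eq:degree}, $\chi(F(a_1,\dots,a_{N+1}))$ is a finite sum of homogeneous rational functions of degree at most zero. These functions are not all zero, because the products span a space containing $\mathbf1$. Let $F_0$ be the component of the largest degree which occurs for any choice of the $a_i$. In that degree, \eqref{eq:ward}, the derivative property and $\chi\circ u_{(0)}=0$ give
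\begin{gather*}
 F_0(\dots,u_{(-1)}a_i,\dots)=\chi(u)F_0(\dots,a_i,\dots),\qquad
 F_0(\dots,L_{-1}a_i,\dots)=0,\\
 \sum_iF_0(\dots,u_{(0)}a_i,\dots)=0 .
\end{gather*}
Evaluating at a generic point $(z_i)$, we obtain a nonzero functional on the tensor product of the fibers at $p$ described in Lemma~\ref{lem:shift}(ii).

Since $\chi(J)=0$, the Fock factors affect neither these fibers nor the action on them of $L_{-1}$ and of $u_{(0)}$ for $u\in W^0$. The last fiber is one-dimensional, and these operators act on it by zero. The operator $L_{-1}$ corresponds to the polynomial $p^2/2$. By \eqref{eq:Tshift}, there are therefore vectors $\sigma_i=\alpha_+\ee_{r_i}+\alpha_-\ee_{s_i}$, for $1\le i\le N$, with
\begin{equation}\label{eq:balance}
 (\sigma_i,p)=0\quad\text{for all }i,\qquad\quad
 \sum_i\partial_{\sigma_i}\bar f_u(p)=0\quad\text{for all }u\in W^0 .
\end{equation}

Partition $\{1,\dots,N\}$ into blocks according to the value of $p_a$. The gradients at $p$ of the $\bar f_u$, $u\in W^0$, span the trace-zero vectors that are constant on blocks. Hence the trace-zero vector $\sum_i\sigma_i-\beta(1,\dots,1)$ has coordinate sum zero on each block. As $\alpha_+$ and $\alpha_-$ are independent over $\Q$, a block of size $n$ contains $s_i$ for exactly $n$ values of $i$. We may thus choose $i$ with $|p_{s_i}|=\max_a|p_a|$. The first equation in \eqref{eq:balance} says that $p_{r_i}=tp_{s_i}$. Since $t>1$, this forces $p=0$. Thus $V^\sharp$ is $C_2$-cofinite.

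If $V^\sharp$ has half-integral weights, shift its conformal vector by a multiple of $\partial J$ so as to add $l/2$ to them. It is then a simple vertex operator algebra of CFT type. The subalgebra $U\otimes V_L$ is its fixed-point algebra under a cyclic group, so it is $C_2$-cofinite \cite{Miyamoto2}. The same then holds for the tensor factor $U$.
\end{proof}

\section{Loop operators}\label{sec:loop}
A $V$-module need not be $C_1$-cofinite over $W$, so it need not lie in the tensor category of (W4). We therefore define the operation of encircling a module by analytic continuation. In physics these are the Verlinde loop operators; see \cite{AGGTV}.

\subsection{The Ward connection}
Let $X_1,\dots,X_k$ be $C_1$-cofinite $W$-modules, and let $M$ be any $W$-module. Consider functions $G(x',a_1,\dots,a_k,x;z_1,\dots,z_k)$ of distinct points $z_i\in\C^*$, multilinear in $a_i\in X_i$, $x\in M$ and $x'\in M'$. We fix a bound on the weights of $x$ and $x'$. Impose the $L_{-1}$-derivative property and the Ward identities for the currents $Y(u,z)z^{\wt u-1}g(z)\,dz$, where $g$ is a rational function on $\mathbb P^1$ with poles only at the $z_i$. These currents do not raise the weights of $x$ and $x'$.

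\begin{lemma}\label{lem:connection}
The solutions are the horizontal sections of a finite-rank connection with regular singularities along the diagonals. Blow up the diagonals to a normal-crossing divisor. At each boundary point, every solution has a convergent expansion in powers and logarithms. Every formal solution with finitely many exponent classes, bounded poles and bounded logarithmic degree converges.
\end{lemma}
\begin{proof}
The choice $g=(z-z_i)^{-1}$ expresses the value on $u_{(-1)}a_i$ through arguments of smaller total weight $\sum\wt a_j$. The quotient by the Ward relations is therefore coherent. It carries an integrable connection, so it is a vector bundle.

In this reduction, a pole of order $n$ in $z_i-z_j$ is accompanied by a drop in weight of at least $n$. The terms which act on $x$ or $x'$ lower the weight and have no pole. Multiply each component by $(z_i-z_j)^{\sum\wt a_l}$. The system then has a simple pole at a generic point of the diagonal $z_i=z_j$. This proves regularity. The remaining statements follow from \cite[Chapter~II]{Deligne}; for formal solutions see \cite[Section~5.3]{Xu}.
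\end{proof}

\subsection{The two loops}
Fix $\nu\in P_+$, and put $X^+=T_{\nu,0}$ and $X^-=T_{0,\nu}$. Let $h^\pm$ be their lowest weights, and let $a^\pm\in X^\pm$ and $b^\pm\in(X^\pm)'$ be top vectors. Let $\cY^\pm:X^\pm\times(X^\pm)'\to W$ be the evaluation intertwining operator. The summands of $X^\pm\bo(X^\pm)'$ other than $W$ have irrational lowest weights. Consequently, when $a^\pm$ approaches $b^\pm$, the term of exponent $-2h^\pm$ comes from the vacuum vector alone.

A \emph{matrix coefficient} of $M$ is a functional $\xi(u)=\langle x',Y(u,1)x\rangle$ on $W$. By Lemma~\ref{lem:connection}, the series
\[
 F^\pm(z)=\xi\bigl(\cY^\pm(a^\pm,z-1)b^\pm\bigr)
\]
converges near $z=1$ and continues along $z=e^{i\theta}$. Continue $F^+$ from $\theta=0$ to $\theta=2\pi$, and $F^-$ from $\theta=2\pi$ to $\theta=0$. Let $\Phi^\pm(\xi)$ be the logarithm-free coefficient of $(z-1)^{-2h^\pm}$ at the endpoint, with branches fixed once and for all. This number is linear in $\xi$, and it depends only on the functional $\xi$.

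Let $\chi_\nu$ be the character of $\GL_N$ with highest weight $\nu$, and put
\[
 \chi_\nu^\pm(p)=\chi_\nu\bigl(e^{\pm2\pi i\alpha_\pm p}\bigr).
\]
For a finite-dimensional quotient ring $B$ of $\C[\h]$, let $\pi_B$ be the Fock module over $B$ with the tautological momentum.

\begin{proposition}\label{prop:loopvalue}
After multiplying $\Phi^\pm$ by nonzero constants, we have $\Phi^\pm(\xi)=\langle x',\chi^\pm_\nu(p)x\rangle$ for every matrix coefficient of every $\pi_B$.
\end{proposition}
\begin{proof}
First take $M=T_{\lambda,\mu}$, which lies in the tensor category. Analytic continuation is then given by associativity and braiding. Up to a nonzero constant independent of $M$, the operation defining $\Phi^+$ is the partial trace over $X^+$ of the double braiding with $M$. For $\Phi^-$ it is the partial trace over $X^-$ of the inverse double braiding. Since $\cC^+$ and $\cC^-$ centralize each other, these are the quantum group values $\chi_\nu(q_+^{2(\lambda+\rho)})$ and $\chi_\nu(q_-^{-2(\mu+\rho)})$. Up to a sign depending only on $\nu$, they equal $\chi^\pm_\nu(p_{\lambda,\mu})$. This fixes the constants.

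Next fix $x,x'$ in the common underlying space of the $\pi_p$ and its dual. The rescaled two-point system of Lemma~\ref{lem:connection} has the form
\[
 (z-1)\partial_zG=\bigl(A_0+(z-1)A_1(z,p)\bigr)G .
\]
Here $A_1$ is polynomial in $p$ and holomorphic for $z\in\C^*$. The matrix $A_0$ is constant, since the terms acting on $x,x'$ are less singular. The series $F^\pm$ has coefficients polynomial in $p$. The recursion for them shows that it converges locally uniformly in $p$, so its continuation is entire in $p$. The exponents at $z=1$ do not depend on $p$. The required coefficient is thus extracted by a fixed combination of monodromy translates, followed by a Cauchy integral. Hence $\Phi^\pm(\xi)$ is entire in $p$, and its formation commutes with $\partial_p$.

If all consecutive differences in $\lambda$ and $\mu$ are large, then \eqref{eq:BGG} shows that $T_{\lambda,\mu}$ agrees with $\pi_{p_{\lambda,\mu}}$ at the levels of $x$ and $x'$. Since $t$ is irrational, these momenta $p_{\lambda,\mu}$ are dense in $\R^N$ in the Euclidean topology. The formula therefore holds for all $\pi_p$. Differentiating in $p$ gives it for $\pi_B$.
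\end{proof}

We use this normalization from now on.

\begin{theorem}\label{thm:loop}
Let $A=V^{(0)}$, or let $A=V$ with $m$ even. If $T_\nu\subset A$, then $\Phi^+(\xi)=\Phi^-(\xi)$ for every matrix coefficient of every $A$-module $M$.
\end{theorem}
\begin{proof}
Choose nonzero intertwining operators $\cY:X^+\times X^-\to T_\nu$ and $\cY':(X^+)'\times(X^-)'\to T_{\nu^*}$. They involve only integral powers. Put
\[
 \mathcal U=Y_A\bigl(\cY(a^+,z_1-z_2)a^-,z_2-z_4\bigr)\cY'(b^+,z_3-z_4)b^-,\qquad
 G=\langle x',Y_M(\mathcal U,z_4)x\rangle .
\]
This is a component of a formal solution at the corner $|z_1-z_2|,|z_3-z_4|\ll|z_2-z_4|\ll|z_4|$. By Lemma~\ref{lem:connection} it converges and continues analytically. The coefficients of its expansion along a boundary stratum continue along that stratum. We use two consequences.

(a) The expansion in $z_1-z_2$ and $z_3-z_4$ has coefficients $\langle x',Y_M(a,z_2)Y_M(b,z_4)x\rangle$, with $a\in T_\nu$ and $b\in T_{\nu^*}$. These are rational functions. So $G$ is unchanged when the pair $(z_1,z_2)$ is carried around the origin.

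(b) When all four points are close, $G$ is given by the same formula, with each weight component of $\mathcal U$ continued analytically. The function $\mathcal U$ represents the multiplication morphism
\[
 X^+\bo X^-\bo(X^+)'\bo(X^-)'\longrightarrow A,
\]
and continuation composes this morphism with associativity and braiding isomorphisms. Taking the coefficient of $(z_2-z_4)^{-2h^-}$ restricts it to the summand $W$ of $X^-\bo(X^-)'$. The result is a morphism $X^+\bo(X^+)'\to A$. Since $A$ contains no $T_{\lambda,0}$ with $\lambda\ne0$, this morphism is a multiple of evaluation. The multiple is nonzero, because $W$ occurs once in the fourfold product and lies in $T_\nu\cdot T_{\nu^*}$. It is also independent of $M$. The same statements hold with the signs exchanged.

Fix $r>1$ close to $1$, and restrict $G$ to the square
\[
 (z_1,z_2,z_3,z_4)=(re^{i\theta_1},e^{i\theta_2},r,1),\qquad0<\theta_1,\theta_2<2\pi .
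\]
Statement (b) applies near the vertex $(0,0)$. Using (a) along the diagonal of the square, it also applies near $(2\pi,2\pi)$. On the edge $\theta_2=0$, the coefficient of $(z_2-z_4)^{-2h^-}$ is therefore
\[
 c^+\langle x',Y_M(\cY^+(a^+,z_1-r)b^+,r)x\rangle,
\]
continued from $\theta_1=0$. On the edge $\theta_1=2\pi$, the coefficient of $(z_1-z_3)^{-2h^+}$ is $c^-F^-(z_2)$, continued from $\theta_2=2\pi$. The constants $c^\pm$ are nonzero and do not depend on $M$ or $r$.

At the vertex $(2\pi,0)$, the divisors $z_1=z_3$ and $z_2=z_4$ cross normally. The two coefficient extractions therefore commute. Rescaling $r$ to $1$ in the first expression only applies $r^{\pm L_0}$ to $x'$ and $x$. Letting $r\to1$ gives $c^+\Phi^+(\xi)=c^-\Phi^-(\xi)$.

Finally, take $M=A$ and $x=\mathbf1$, which has momentum $\beta\rho$. Since $m|\nu|$ is even, $(m-2)\rho$ pairs integrally with all weights of $\nu$. Hence $\chi_\nu^+(\beta\rho)=\chi_\nu^-(\beta\rho)$. Up to sign, this value is a quantum dimension, and it is nonzero because $q_+$ is not a root of unity. So $c^+=c^-$.
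\end{proof}

\section{Pseudo-traces as distributions}\label{sec:dist}
We treat two cases together:
\[
 (A,W_A,\fa,X)=(U,W^0,\h_0,Q)\qquad\text{or}\qquad(V,W,\h,\Z^N)\ \text{ with $m$ even.}
\]
In the first case we use Fock modules for the Heisenberg algebra of $\h_0$, and we tensor with $H$ when applying Section~\ref{sec:loop}. Put $r=\dim\fa$. A \emph{distribution} is a formal sum $D=\sum_hD_h$ of functionals on $\C[\fa]$ with two properties. Each $D_h$ factors through a finite-dimensional quotient ring supported on $h(p)=h$. Only finitely many $D_h$ are nonzero below any bound on $\Re h$.

Let $\tr_n(u)\in\C[\fa]$ be the trace of $o(u)$ on the $n$th level of $\pi_p$. This polynomial is symmetric. Indeed, for a Zariski-dense set of momenta $p=p_{\lambda,\mu}$, all the modules $\pi_{wp}$ agree with $L(p)$ up to level $n$.

\subsection{The support of a pseudo-trace}
Let $I$ be the ideal of entire functions on $\fa$ generated by the $\chi_\nu^+-\chi_\nu^-$ with $\nu\in X\cap P_+$. Fix $P$, $E$, $\varphi$ and $Z$ as in (P1).

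\begin{proposition}\label{prop:dist}
There is a unique $S_N$-invariant distribution $D$ such that
\begin{equation}\label{eq:dist}
 \tr^\varphi_{P_h}o(u)=\sum_{n\ge0}D_{h-n}(\tr_n(u))\qquad(u\in W_A,\ h\in\C).
\end{equation}
It satisfies $ID=0$. If $\varphi$ vanishes on the idempotents of $E$, then $D$ vanishes on the function which is $1$ near a given point and $0$ near the rest of the support.
\end{proposition}
\begin{proof}
We use induction on $\Re h$. Let $D_h$ be the difference between the left side of \eqref{eq:dist} and the terms with $n>0$. Those terms are traces on modules $\pi_B$, where $B$ is $\C[\fa]$ modulo the annihilator of $D_{h-n}$. We may thus evaluate $D_h$ on any product of modes of total degree zero.

If such a product passes through a lower weight, then $D_h$ kills it, by cyclicity and \eqref{eq:dist} at that weight. By \eqref{eq:zhu}, $D_h$ descends to $A(W_A)=\C[\fa]^{S_N}$, and its value on $o(u)o(v)$ is $D_h(f_uf_v)$. Only finitely many finite-dimensional weight spaces are involved, so $D_h$ kills an ideal of finite codimension. If $(L_0-h)^k$ kills $P_h$ for all $h$, then $(h(p)-h)^k$ kills $D_h$. Extend $D_h$ to $\C[\fa]$ by averaging over $S_N$. This proves existence and uniqueness.

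Fix $v\in W_A$. The functional $u\mapsto D_h(f_uf_v)$ is a linear combination of matrix coefficients of $P$ and of the earlier modules $\pi_B$. On these $\Phi^+=\Phi^-$, by Theorem~\ref{thm:loop}, Proposition~\ref{prop:loopvalue} and induction. The same functional is a top-level matrix coefficient of the module $\pi_B$ attached to $D_h$. Hence $D_h((\chi_\nu^+-\chi_\nu^-)f_v)=0$. This gives $ID_h=0$.

Suppose that $\varphi$ kills idempotents. Then $\tr^\varphi$ kills all idempotent endomorphisms of projective modules. Choose $v$ such that $f_v$ equals $1$ on one orbit in the support of $D_h$ and $0$ on the others. Let $e$ be the spectral projector of $o(v)$ for the eigenvalue $1$. It is one polynomial in $o(v)$ on all the spaces involved. Then $\tr^\varphi_{P_h}e=0$. The trace of $e$ on a level of $\pi_B$ is locally constant on $\operatorname{Spec}B$, so the terms with $n>0$ vanish by induction. Thus $D_h$ kills the indicator function of the orbit. By invariance, it kills that of each point.
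\end{proof}

Let $X^*$ be the dual lattice of $X$ in $\fa$. For $w\in S_N$ put
\begin{equation}\label{eq:Lambda}
 \Lambda_w=\{p\in\fa:(\alpha_++\alpha_-w)p\in X^*\}=(\alpha_+w+\alpha_-)(m-w-w^{-1})^{-1}X^* .
\end{equation}
This is a real lattice. Its points have the form $\alpha_+wy+\alpha_-y$ with $y$ rational.

\begin{lemma}\label{lem:scheme}
The zero set of $I$ is $\bigcup_w\Lambda_w$. At each zero, $I$ contains the $N^2$th power of the maximal ideal. Outside a finite union of hyperplanes, $I$ equals the maximal ideal at each zero.
\end{lemma}
\begin{proof}
The $\chi_\nu$ span the invariant regular functions on the torus $\fa/X^*$. So $p$ is a zero exactly when $\alpha_+p$ and $-\alpha_-p$ are conjugate in this torus. This gives the first assertion.

Let $p_0\in\Lambda_w$, and put $s=\alpha_+p_0$ and $x=\alpha_+(p-p_0)$. Near $p_0$, the ideal $I$ is generated by the functions $f(s+x)-f(s+twx)$ with $f$ invariant. To any finite order, the germs $f(s+x)$ include all germs invariant under the stabilizer of $s$ in $S_N$. For every homogeneous symmetric polynomial $g$, the completed ideal therefore contains $(1-t^{\deg g})g(x)$. So it contains each $x_a^N$, and the second assertion follows.

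If the stabilizer is trivial, the ideal contains the coordinates of $(1-tw)x$, so it is maximal. Otherwise $(1-w')s$ is rational for some $w'\ne1$. Write $p_0=\alpha_+wy+\alpha_-y$, so that $s=t^{-1}wy-y$. Since $t$ is irrational, $w'wy=wy$. This places $p_0$ in one of finitely many proper subspaces.
\end{proof}

\subsection{The Fourier transform}
Define a formal power series in $\zeta\in\fa$ by
\[
 \Theta_D(\zeta,\tau)=D\bigl(e^{2\pi i(\zeta,p)+\pi i\tau p^2}\bigr).
\]
It determines $D$, since each $D_h$ can be read off from the terms without powers of $\tau$ in the $q$-expansion.

\begin{proposition}\label{prop:uncertainty}
Let $D$ and $SD$ be the distributions of $Z$ and $SZ$. The coefficients of $\Theta_D$ converge on the upper half-plane, and
\begin{equation}\label{eq:fourier}
 \Theta_{SD}(\zeta,\tau)=(-i\tau)^{-r/2}D\bigl(e^{-\pi i(p-\zeta)^2/\tau}\bigr).
\end{equation}
If the distribution of a pseudo-trace is supported on a finite union of hyperplanes, then it is zero.
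\end{proposition}
\begin{proof}
Put $G=-E_2/12$, and let $\Delta$ be the Laplacian on $\fa$. The fields $J_a+\beta\rho_a$ have square-bracket weight one and zero modes $p_a$. For $u\in W_A$ with $\wt[u]=k$, Wick's formula for Heisenberg traces \cite{DMN} gives
\[
 \sum_n\tr_n(u)q^{n-r/24}=\eta^{-r}e^{G\Delta/2}\Bigl(f+\sum_jg_jf_j\Bigr).
\]
Here $f$ is the degree-$k$ part of $f_u$. The $g_j$ are linearly independent modular forms of positive weight, and $f_j$ is homogeneous of degree $k-\wt g_j$. The $f_j$ are symmetric, because the left side is.

By (W1), every homogeneous symmetric $f$ occurs in this way. Induction on $k$ and \eqref{eq:dist} now give
\[
 D\bigl((e^{G\Delta/2}f)\,q^{p^2/2}\bigr)=\eta^r\sum_ig_iZ(v_i,\tau),\qquad\wt g_i+\wt[v_i]=k .
\]
The modular forms $g_i$ and the vectors $v_i\in W_A$ depend only on $f$. This proves convergence. It also shows that the series $\widehat\Theta_D=e^{-2\pi^2G\zeta^2}\Theta_D$ satisfies
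\[
 \widehat\Theta_{SD}(\zeta,\tau)=(-i\tau)^{-r/2}\widehat\Theta_D(\zeta/\tau,-1/\tau).
\]
Since $G(-1/\tau)=\tau^2G(\tau)-\tau/2\pi i$, this is \eqref{eq:fourier}.

For the last assertion, write the given distribution as $SD$. By Proposition~\ref{prop:dist} and Lemma~\ref{lem:scheme}, its order is bounded. So it is killed by a nonzero polynomial $f$, namely a power of a product of equations of the hyperplanes. Apply $f(\partial_\zeta/2\pi i)$ to \eqref{eq:fourier}. It follows that the series $\Theta$ attached to $f(\partial_p/2\pi i)D$ vanishes, and hence $f(\partial_p/2\pi i)D=0$. The distributions supported at one point form a free module over $\C[\partial_p]$. Therefore $D=0$, and $SD=0$ by \eqref{eq:fourier}.
\end{proof}

\section{Rationality and the main theorems}
\subsection{Restriction to the $W$-algebra}
Choose $\epsilon\in\{0,\frac12\}$ with $\epsilon\equiv mN/2\pmod\Z$. Then $L_0'=L_0+\epsilon\,o(J)/\beta$ defines an integer grading on $V$. In the next proposition, weights and Zhu's products refer to this grading. It agrees with the original grading on $V^{(0)}$.

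\begin{proposition}\label{prop:restrict}
Let $M$ be a $V$-module with a commuting action of $E$. Suppose that the joint generalized eigenspaces $M_{h,j}$ of $L_0'$ and $o(J)/\beta$ are projective over $E$. If $\tr^\varphi_{M_{h,j}}o(u)=0$ for all $h,j$ and all $u\in W$, then the same holds for all $u\in V^{(0)}$.
\end{proposition}
\begin{proof}
Suppose not. Among the pairs for which $\psi=\tr^\varphi_{M_{h,j}}o(\cdot)$ is nonzero on $V^{(0)}$, choose one with $(\Re h,\Re j)$ lexicographically minimal. By cyclicity, a product of modes has trace zero on $M_{h,j}$ if it passes through an eigenspace with a smaller pair.

Let $\mathcal N$ be the space of $v\in V^{(0)}$ such that $\psi(u*v)=0$ for all $u\in W$. It contains $W$ by hypothesis. By \eqref{eq:zhu}, it is stable under left $*$-multiplication by $W$. It also contains $a*b$ for $a\in V^{(l)}$ and $b\in V^{(-l)}$ with $l>0$, since $o(b)$ lowers $j$. The product $a*b$ equals $a_{(-1)}b$ plus terms of lower weight. Proposition~\ref{prop:span} and induction on the weight now give $\mathcal N=V^{(0)}$. This contradicts $\psi\ne0$.
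\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:C2}, facts (P1) and (P2) apply to $U$. Let $P$ be a projective generator and put $E=\End_U(P)$. Let $\varphi$ be a symmetric linear function which kills the idempotents of $E$. We claim that $\varphi=0$.

Let $D$ be the distribution of $\varphi$. At a zero where $I$ is the maximal ideal, $D$ is a multiple of the delta function. The last part of Proposition~\ref{prop:dist} shows that this multiple is zero. By Lemma~\ref{lem:scheme}, $D$ is supported on finitely many hyperplanes. Thus $D=0$ by Proposition~\ref{prop:uncertainty}. In other words, the $\varphi$-traces on $P$ vanish on $W^0$.

The $U^{(l)}$ are simple currents, and $U^{(N)}\cong U$ \cite{CKLR}. Each $U^{(l)}\bo P$ is therefore a projective generator with endomorphism algebra $E$. By the preceding paragraph, its $\varphi$-traces also vanish on $W^0$.

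The monodromy of $U^{(1)}$ with $P$ has order dividing $N$. Let $P=\bigoplus_iP^i$ be its eigenspace decomposition. Choose real numbers $s_i$ such that $P^i\otimes F_{s_i}$ has trivial monodromy with $V^{(1)}$. Induction \cite{CKM1,CKLR} gives a $V$-module
\[
 M=\bigoplus_i\bigoplus_{l\in\Z}(U^{(l)}\bo P^i)\otimes F_{s_i+l\kappa},
\]
with a commuting action of $E$. The lowest weights of the Fock factors grow quadratically in $l$, so $M$ is grading restricted for $L_0'$. Its joint eigenspaces are projective over $E$, and their $\varphi$-traces vanish on $W=W^0\otimes H$. By Proposition~\ref{prop:restrict}, they vanish on $U\otimes H$. The $s_i$ are distinct modulo $\kappa\Z$, except possibly for blocks of $P$ related by the $U^{(l)}$. To avoid this ambiguity, apply the argument separately to the restriction of $\varphi$ to each factor $\End_U(P^i)$ of $E$. Taking $l=0$, we find that the $\varphi$-traces on $P$ vanish on all of $U$. By (P1), $\varphi=0$.

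Any symmetric linear function on $E$ agrees on idempotents with a linear combination of irreducible characters. By the claim it equals that combination, so it kills the radical of $E$. By (P2), some such function is nondegenerate. Hence $E$ is semisimple, and so is the module category. As $U$ is $C_2$-cofinite, it is rational \cite{McRae1}, and therefore strongly rational.

The central charge is that of $W^0$. Formula \eqref{eq:char} follows from \eqref{eq:BGG}; the terms with $y$ fixed by a transposition cancel in pairs. The momenta in the top level of a simple module are real, by Proposition~\ref{prop:dist} and Lemma~\ref{lem:scheme}. So the effective central charge is at most $N-1$. For the reverse inequality, note that on $\C^N$
\begin{equation}\label{eq:molien}
 \det(m-w-w^{-1})=t^{-N}\det(t-w)^2,\qquad
 \frac1{N!}\sum_w\frac{\sgn(w)}{\det(t-w)}=\prod_{i=1}^N\frac1{t^i-1}.
\end{equation}
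The second identity is Molien's formula for alternating polynomials. By Poisson summation, the coefficient of $q^{-(N-1)/24}$ in the $S$-transform of \eqref{eq:char} is a positive multiple of this nonzero sum. This gives equality.
\end{proof}

\subsection{The simple modules}
Let $m$ be even. Then $V$ is a $\Z/N\Z$-graded simple current extension of $U\otimes V_L$. It is therefore strongly rational \cite{Yamauchi}. Let $D_M$ be the distribution of the trace function of a simple $V$-module $M$, and let $\cD$ be the span of the $D_M$. The trace functions are linearly independent \cite{Zhu}. By Proposition~\ref{prop:restrict}, the $D_M$ form a basis of $\cD$.

\begin{lemma}\label{lem:measure}
Each $D_M$ is a sum of delta functions with rational coefficients of size $O(e^{C|p|})$. Its support lies in $S_N(p+\Gamma)$ for a single $p$.
\end{lemma}
\begin{proof}
By (W2), the $W$-module $M$ decomposes according to the classes of momenta modulo $S_N$ and $\Gamma$. If $T$ maps one component nontrivially to another, there is a nonzero intertwining operator between simple subquotients of the two. By \eqref{eq:Tshift} and Lemma~\ref{lem:shift}(i), the components then coincide. The same holds for $\bar T$. Since $T$ and $\bar T$ generate $V$, there is only one component.

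Within a linkage class, the matrix $[\pi_p:L(p')]$ is unitriangular and has size at most $N!$. Inverting it expresses the trace on $M$ as an integral combination of Fock traces. Up to weight $h$, the entries of these matrices and the multiplicities $[M:L(p)]$ are bounded by dimensions of weight spaces. These dimensions are $O(e^{C\sqrt h})$ by modularity. This gives the estimate.
\end{proof}

Identify $L_w$ with the lattice $(\alpha_+w+\alpha_-)\Z^N$. It has the required Gram matrix, and $L_w^*=\Lambda_w$. By \eqref{eq:Lambda} and the independence of $\alpha_\pm$, the set $\Lambda_w\cap\Lambda_{w'}$ lies in a hyperplane whenever $w\ne w'$. The counting measures of the cosets $p+L_w$, with $w\in S_N$ and $p\in\Lambda_w/L_w$, are therefore linearly independent. Let $\cE$ be the space of $S_N$-invariants in their span. By Poisson summation, the transformation \eqref{eq:fourier} acts on $\cE$ through the unitary Fourier transforms of the groups $\Lambda_w/L_w$. By \eqref{eq:BGG},
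\begin{equation}\label{eq:DV}
 D_V=\frac1{N!}\sum_w\sgn(w)\sum_{y\in\rho+\Z^N}\delta_{(\alpha_+w+\alpha_-)y}\ \in\ \cD\cap\cE .
\end{equation}

Let $\gamma=\left(\begin{smallmatrix}m&-1\\1&0\end{smallmatrix}\right)$ act on $(\Q/\Z)^2$. To $p=\alpha_+wy+\alpha_-y\in\Lambda_w$ attach the points $P_a=((wy)_a,y_a)$. They depend only on $p$ modulo $\Gamma$. This identifies $\Lambda_w/L_w$ with the group of $N$-tuples satisfying $P_{w^{-1}a}=\gamma P_a$. Each $d$-cycle of $w$ thus contributes a factor $\operatorname{Fix}(\gamma^d)$, of order $t^d+t^{-d}-2$. Let $\mathcal F_d$ be the space of $\gamma$-invariant functions on $\operatorname{Fix}(\gamma^d)$. Summing over cycle types gives
\begin{equation}\label{eq:sym}
 \cE\cong\bigoplus_{\sum dk_d=N}\ \bigotimes_{d=1}^N\operatorname{Sym}^{k_d}\mathcal F_d .
\end{equation}

\begin{proposition}\label{prop:DE}
We have $\cD=\cE$.
\end{proposition}
\begin{proof}
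The Lie algebra $\bigoplus_{d\le N}\mathfrak{gl}(\mathcal F_d)$ acts on \eqref{eq:sym} by derivations. Let $\mathfrak g$ be the stabilizer of $\cD\cap\cE$. It is stable under conjugation by the Fourier transform.

Let $g$ be any function on $(\Q/\Z)^2$. By Lemma~\ref{lem:measure}, multiplication by $\sum_ag(P_a)$ acts on each $D_M$ by a scalar. So $\mathfrak g$ contains the element which acts on each $\mathcal F_d$ as multiplication by $\sum_{i<d}g\circ\gamma^i$. The image of $\mathfrak g$ in $\mathfrak{gl}(\mathcal F_d)$ thus contains all matrices that are diagonal in the basis of orbits. It also contains the Fourier conjugate of the projector at $0$, all of whose entries are nonzero. Hence that image is all of $\mathfrak{gl}(\mathcal F_d)$.

Since $t>3$, the fixed-point count shows that $\gamma$ has an orbit of exact period $d$ for every $d$, and that $\dim\mathcal F_d\ge2$. The indicator function of such an orbit gives an element of $\mathfrak g$ which is zero on $\mathcal F_{d'}$ for $d'<d$ and is not scalar on $\mathcal F_d$. The ideal of $\mathfrak g$ killing all $\mathcal F_{d'}$ with $d'<d$ therefore has an image containing $\mathfrak{sl}(\mathcal F_d)$. Taking derived algebras, descending induction on $d$ gives $\mathfrak g\supset\bigoplus_d\mathfrak{sl}(\mathcal F_d)$. The summands of \eqref{eq:sym} are irreducible and pairwise non-isomorphic under this algebra. By \eqref{eq:DV}, $D_V$ has a nonzero component in each of them. Hence $\cE\subset\cD$.

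Conversely, let $D\in\cD$, and choose $\ell_w\in L_w$ for each $w$. The function $\prod_w(1-e^{2\pi i(\ell_w,p)})$ vanishes on the support of $SD$. By Lemma~\ref{lem:measure}, \eqref{eq:fourier} holds for all complex $\zeta$. Translating $\zeta$ gives
\begin{equation}\label{eq:difference}
 \sum_{\Omega\subset S_N}(-1)^{|\Omega|}D\Bigl(p+\sum_{w\in\Omega}\ell_w\Bigr)=0\qquad(p\in\R^N),
\end{equation}
where $D(p)$ denotes the mass at $p$.

Fix $w$ and $\ell_w$. Suppose that $p$ and $p+\ell_w$ lie in $\Lambda_w$ and in no other $\Lambda_{w'}$. Consider a subset $\Omega\not\subset\{w\}$ and an element $v\in S_N$. The choices of $(\ell_{w'})_{w'\ne w}$ for which the corresponding point in \eqref{eq:difference} lies in $\Lambda_v$ form a set that is empty or a coset of infinite index. Finitely many such cosets do not cover a lattice. For a suitable choice, \eqref{eq:difference} therefore reduces to $D(p)=D(p+\ell_w)$.

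Thus $D$ agrees with an element of $\cE$ outside finitely many hyperplanes. The difference lies in $\cD$, so it vanishes by Proposition~\ref{prop:uncertainty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gl}]
Strong rationality was proved above. The transformation $\tau\mapsto\tau+1$ multiplies a distribution by $e^{\pi ip^2-\pi iN/12}$. Together with \eqref{eq:fourier} and Proposition~\ref{prop:DE}, this proves (i).

The dimension of $\mathcal F_d$ is the number of periodic orbits $O$ of $\gamma$ whose length divides $d$. By \eqref{eq:sym}, $\dim\cE$ is the coefficient of $z^N$ in $\prod_{k\ge1}\zeta_\gamma(z^k)$, where
\[
 \zeta_\gamma(z)=\prod_O(1-z^{|O|})^{-1}=\exp\sum_{d\ge1}\frac{t^d+t^{-d}-2}{d}z^d
 =\frac{(1-z)^2}{(1-tz)(1-t^{-1}z)} .
\]
This proves (ii).

By \eqref{eq:DV} and \eqref{eq:molien},
\begin{equation}\label{eq:Svo}
 (SD_V)(0)=t^{N/2}\prod_{i=1}^N(t^i-1)^{-1}\ne0 .
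\end{equation}
So some simple module $M_0$ has the least possible weight $h(0)$. The only momentum in its top level is $0$, so charged zero modes act there by zero. By Proposition~\ref{prop:span}, the Zhu algebra of $V$ acts on that level through $A(W)$, by a rule independent of $M_0$. Hence $M_0$ is unique, its top level is one-dimensional, and $M_0'\cong M_0$. It follows that $(SD_M)(0)$ is the entry $S_{M,M_0}$ of the $S$-matrix.

The ratio $S_{M,M_0}/S_{V,M_0}$ is the limit of $\operatorname{ch}M/\operatorname{ch}V$ as $\tau\to0$ along the imaginary axis, so it is nonnegative. By the Verlinde formula \cite{HuangMod}, it is a character of the fusion ring. It therefore equals $\FP M$ \cite[Proposition~3.3.6]{EGNO}. Each $D_M$ is a rational combination of counting measures, so \eqref{eq:molien} shows that $\FP M\in\Q(t)$. Finally, $S$ is symmetric and $S^2$ is charge conjugation, which gives $\sum_MS_{M,M_0}^2=1$. Thus $\FP(\operatorname{Rep}V)=S_{V,M_0}^{-2}$, and \eqref{eq:Svo} proves (iii).
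\end{proof}

\end{document}
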